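# Donsker's theorem and the law of the iterated logarithm for empirical distribution functions under summable strong mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(X_k)$ be a stationary sequence in $\mathbb R^d$ whose strong mixing coefficients are summable. We prove that its empirical distribution function satisfies Donsker's theorem, an almost sure invariance principle in the supremum norm, and a maximal inequality with no logarithmic loss. No weaker condition on the mixing rate suffices. The results extend to marked empirical processes under the condition of Doukhan, Massart and Rio.

## 1. Introduction

For a strictly stationary sequence $(Z_k)_{k\in\mathbb Z}$, Rosenblatt's coefficients are
$$\alpha(k)=\sup\{|P(E\cap F)-P(E)P(F)|:\ E\in\sigma(Z_i,i\le0),\ F\in\sigma(Z_i,i\ge k)\},\qquad k\ge1,$$
and we set $\alpha(0)=1/4$. Suppose that $Z_k=X_k\in\mathbb R^d$. By Ibragimov's theorem [11], the finite-dimensional distributions of the empirical process converge as soon as
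$$\sum_k\alpha(k)<\infty. \tag{1}$$
To our knowledge it has remained open, even for $d=1$, whether (1) also gives Donsker's theorem or the uniform law of the iterated logarithm (LIL). We prove that it gives both.

### Previous results

*Weak convergence.* Donsker's theorem was proved under $\alpha(k)=O(k^{-a})$ by Yoshihara [18] for $a>3$ and by Shao and Yu [17] for $a>1+\sqrt2$. The best result is Rio's [16, Chapter 7]: $a>1$ suffices in every dimension. Bücher [3] extended it to the sequential process. Summability was known to suffice for the larger coefficients of absolute regularity (Rio [15]). Under (1) alone, Rio [16, Proposition 7.1] bounded the second moment of the normalized Kolmogorov–Smirnov statistic by $O(\log^2n)$ when $d=1$.

*Almost sure results.* Strong approximation by a Kiefer process, and hence the LIL, was obtained for $d=1$ by Berkes and Philipp [1] with $a=8$ and by Yoshihara [19] with $a>3$. Dhompongsa [8] obtained it for $a>d+2$. Dedecker, Merlevède and Rio [6, 7] reached $a>1$ for coefficients of absolute regularity type. These approximations have smaller error terms than ours, but all require polynomial decay strictly faster than $1/k$.

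### New results

We allow real marks. Let $Z_k=(X_k,W_k)\in\mathbb R^d\times\mathbb R$ be strictly stationary, and put $Q(u)=\inf\{x\ge 0:P(|W_0|>x)\le u\}$. Assume that
$$\sum_{k\ge0}\int_0^{\alpha(k)}\bigl(1+Q(u)^2\bigr)\,du\le A<\infty. \tag{2}$$
This is the condition for the scalar central limit theorem [9] and the scalar LIL [14]. The usual empirical process is the case $W_k\equiv1$, **where (2) is just (1)**.

For $t,t'\in\mathbb R^d$, with the coordinatewise order, set
$$Y_k(t)=W_k1_{X_k\le t}-E[W_01_{X_0\le t}],\qquad S_n=\sum_{k=1}^nY_k,\qquad \Gamma(t,t')=\sum_{k\in\mathbb Z}E[Y_0(t)Y_k(t')].$$
Write $\|\cdot\|$ for the supremum norm in $t$. Put $S_n^*=\max_{k\le n}\|S_k\|$ and $\ell_n=\sqrt{2n\log\log n}$.

**Theorem 1.** *Assume (2). Then $\Gamma$ is the covariance of a tight centered Gaussian element $G$ of $\ell^\infty(\mathbb R^d)$, and the following hold.*

*(i) The process $n^{-1/2}S_{\lfloor nu\rfloor}(t)$ converges weakly in $\ell^\infty([0,1]\times\mathbb R^d)$ to the tight centered Gaussian process with covariance $(u\wedge u')\Gamma(t,t')$.*

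*(ii) On an enlarged probability space there are independent copies $G_1,G_2,\dots$ of $G$ such that*
$$\Bigl\|S_n-\sum_{k\le n}G_k\Bigr\|=o(\ell_n)\quad\text{a.s.}$$
*Consequently, $(S_n/\ell_n)$ is almost surely relatively compact, its limit set is the unit ball of the reproducing kernel Hilbert space of $\Gamma$, and $\limsup\|S_n\|/\ell_n=\sup_t\Gamma(t,t)^{1/2}$.*

*(iii) For all $n$, $E(S_n^*)^2\le C(d,A)\,n$. If $W_k\equiv1$, then*
$$E(S_n^*)^2\le C(d)\,n\sum_{k\ge0}\alpha(k).$$

No continuity of the law of $X_0$ is assumed. The next statement shows that (1) is the exact condition on the rate. Scalar counterexamples of this kind are known [2, 9], and we include a short one for completeness.

**Theorem 2.** *Let $c_k>0$ be nonincreasing with $\sum c_k=\infty$. There is a stationary sequence of uniform variables on $[0,1]$ with $\alpha(k)\le c_k$ for all $k\ge1$ such that, for $W_k\equiv1$, the sequence $n^{-1/2}S_n(1/2)$ is not tight and $\limsup|S_n(1/2)|/\ell_n=\infty$ a.s.*

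### Method

We start from the method that Dedecker and Merlevède [5] used for the Kantorovich distance $n^{-1}\int|S_n(t)|\,dt$. Strong mixing provides no useful general coupling of function-valued blocks with independent ones. They therefore couple *one real coordinate at a time*. This gives a bounded LIL with a constant that can be localized, and they use it to upgrade a Hilbert space result to a stronger norm.

In $L^1$ the coordinatewise coupling errors can be integrated. For a supremum they must be summed, so we use blocks of length $n^{1-c}$ instead of about $\sqrt n$. The difficulty is then to control the large values of such long blocks. Our main new step, Lemma 5, shows that a large value comes from a single time interval. That interval defines a positive random measure which dominates the oscillations of the block at all spatial scales at once. This removes the logarithmic losses.

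## 2. Preliminaries

Constants $C$ depend only on $d$ and $A$, and may change from line to line. Note that $A\ge1/4$, $\sum\alpha(k)\le A$, $\alpha(k)\le A/k$ and $EW_0^2\le4A$.

Besides classical facts about independent and Gaussian variables [12], we use four published results, stated here with our normalization of $\alpha$. In the first two, $f$ and $g$ are measurable functions with $|f(x,w)|,|g(x,w)|\le|w|$.

**(T1) Covariance inequality** [16, Theorem 1.1]. We have
$$|\operatorname{Cov}(f(Z_0),g(Z_k))|\le\gamma_k:=4\int_0^{\alpha(|k|)}Q^2(u)\,du.$$
By (2), $\sum_{k\in\mathbb Z}\gamma_k\le8A$.

**(T2) Fuk–Nagaev inequality** [16, Theorem 6.2, with $r=4$]. Put $\tilde Q=Q+E|W_0|$ and $R(u)=\tilde Q(u)\,\#\{k\ge0:u<2\alpha(k)\}$. Let $F_N=\max_{k\le N}|\sum_{i=1}^k(f(Z_i)-Ef(Z_0))|$. For $\lambda>0$,
$$P(F_N\ge4\lambda)\le4\Bigl(1+\frac{\lambda^2}{32AN}\Bigr)^{-2}+\frac{4N}{\lambda}\int_0^1\tilde Q(u)1_{R(u)>\lambda/4}\,du.$$
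Condition (2) gives $\int_0^1R\tilde Q\le C$. Hence there is a nonincreasing $\theta_0\ge0$ with $\int_0^\infty\theta_0\le C$ such that
$$P(F_N>x)\le CN^2x^{-4}+N\theta_0(x)/x,\qquad x>0. \tag{3}$$

**(T3) Scalar coupling** [16, Lemma 5.2]. Let $\xi$ be real with $|\xi|\le b$, let $\mathcal A$ be a $\sigma$-field, and let $V$ be uniform and independent of $\mathcal A\vee\sigma(\xi)$. There is an $\mathcal A\vee\sigma(\xi,V)$-measurable copy $\xi^*$ of $\xi$, independent of $\mathcal A$, with $E|\xi-\xi^*|\le4b\,\alpha(\mathcal A,\sigma(\xi))$.

**(T4) Invariance principles.** Consider a centered stationary sequence in a separable Hilbert space that satisfies (2), with $Q$ the quantile function of the norm. In the real case it satisfies the weak invariance principle [9]. In general, on an enlarged space, its partial sums are almost surely within $o(\ell_n)$ of the partial sums of i.i.d. centered Gaussian vectors having its asymptotic covariance [4].

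### Reduction to uniform marginals

Let $F_a$ be the distribution function of the $a$-th coordinate of $X_0$. Using an independent i.i.d. sequence to randomize at atoms, write $X_{k,a}=F_a^{-1}(X'_{k,a})$ with $X'_{k,a}$ uniform. This does not increase the mixing coefficients. Moreover, $S_n(t)=S_n'(F_1(t_1),\dots,F_d(t_d))$, and this substitution is a linear contraction for the supremum norm.

We may therefore assume that all coordinates of $X_k$ are uniform on $(0,1]$ and that $t\in[0,1]^d$. For Borel $B\subset(0,1]^d$, put
$$\nu(B)=E[W_01_B(X_0)],\qquad S_n(B)=\sum_{k=1}^n\bigl(W_k1_B(X_k)-\nu(B)\bigr).$$
Thus $S_n(t)=S_n((0,t])$, and $ES_n(B)^2\le8An$ by (T1).

### Grids

A *grid* is a finite set $D$ with $\{0,1\}\subset D\subset[0,1]$. Its *gaps* are the intervals $(u,u']$ between consecutive points. Let $\pi_Dt$ be the largest point of $D^d$ that is at most $t$. The *cell* of $t$ is $\{t':\pi_Dt'=\pi_Dt\}$.

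Let $I_a$ be the gap with left endpoint $(\pi_Dt)_a$, or the empty set if that endpoint is $1$. Put
$$H_D(t)=\bigcup_{a=1}^d\{x:x_a\in I_a\}.$$
For $t',t''$ in the cell of $t$,
$$(0,t']\,\triangle\,(0,t'']\subset H_D(t). \tag{4}$$
Refining $D$ shrinks both the cell and $H_D(t)$.

## 3. Four lemmas

The first lemma adapts the grids to the variance. The use of random signs follows Rio [16, Chapter 7].

**Lemma 3.** *There are grids $D_0\subset D_1\subset\cdots$ with $|D_j|\le C2^j$, whose gaps have length at most $2^{-j}$, such that*
$$ES_n(B)^2\le Cn2^{-j}\quad\text{for all }n,\ t\text{ and Borel }B\subset H_{D_j}(t).$$
*The same grids work for the three marks $W$, $W^+$ and $W^-$.*

*Proof.* Put
$$v(B)=\sum_{V\in\{W,W^+,W^-\}}\ \sum_{k\in\mathbb Z}\bigl|\operatorname{Cov}(V_01_B(X_0),V_k1_B(X_k))\bigr|.$$
Then $ES_n(B)^2\le nv(B)$ for each of the three marks.

Let $B_1,\dots,B_m$ be disjoint, and fix $V$ and $k$. Let $e_i$ be the sign of the covariance for $B_i$, and let $\varepsilon_i$ be independent random signs. The sum over $i$ of the absolute covariances equals
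$$E_\varepsilon\operatorname{Cov}\Bigl(V_0\sum_ie_i\varepsilon_i1_{B_i}(X_0),\ V_k\sum_i\varepsilon_i1_{B_i}(X_k)\Bigr).$$
By (T1) this is at most $\gamma_k$. Hence $\sum_iv(B_i)\le24A$.

Replacing $B$ by $B'$ changes each covariance by at most $2\|W_0\|_2\|W_01_{B\triangle B'}(X_0)\|_2$. By (T1) and dominated convergence, $|v(B)-v(B')|\to0$ uniformly as $P(X_0\in B\triangle B')\to0$. It follows that
$$v_a(I)=\sup\{v(B):B\subset\{x:x_a\in I\}\}$$
is continuous in the endpoints of the interval $I$. It is also monotone in $I$, and its sum over disjoint intervals is at most $24A$.

Starting from $u_0=0$, let $u_{i+1}$ be the largest $u\le1$ with $v_a((u_i,u])\le2^{-j}$. Equality holds at $u_{i+1}$ unless $u_{i+1}=1$. The procedure therefore reaches $1$ in at most $24A2^j+1$ steps.

Let $D_j$ consist of these points, for all $a$ and all levels up to $j$, together with the multiples of $2^{-j}$. Any $B\subset H_{D_j}(t)$ is a disjoint union of $d$ sets with $v\le2^{-j}$. So $ES_n(B)^2\le d^2n2^{-j}$. ∎

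We fix these grids and write $\pi_j=\pi_{D_j}$. The next lemma is a crude bound of Rademacher–Menshov type.

**Lemma 4.** *Let $W_0\ge0$. Suppose that $ES_k(B)^2\le k\delta$ for all $k$ and all Borel subsets $B$ of a Borel set $H$. Then for $N\ge2$,*
$$E\max_{k\le N}\sup_tS_k(H\cap(0,t])^2\le C\bigl(N\delta\log^{2d+2}N+1\bigr).$$

*Proof.* For disjoint $B_i\subset H$, any signed sum $\sum\pm S_k(B_i)$ has the form $S_k(B)-S_k(B')$ with $B,B'\subset H$. Averaging over the signs gives $\sum_iES_k(B_i)^2\le4k\delta$.

Let $h=\lceil\log_2N\rceil$. Consider dyadic boxes $(k,k']\times B$ in $(0,2^h]\times(0,1]^d$ whose time side is at least $1$ and whose space sides are at least $4^{-h}$. There are $(h+1)(2h+1)^d$ shapes. For each shape, stationarity shows that the sum over its boxes of $E(S_{k'}(H\cap B)-S_k(H\cap B))^2$ is at most $4\cdot2^h\delta\le8N\delta$.

If $t\in4^{-h}\mathbb Z^d$, then $(0,k]\times(0,t]$ is a disjoint union of at most one box of each shape. Minkowski's inequality gives the bound for the maximum over such $t$.

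A general $t$ lies between neighboring lattice points $t^-\le t\le t^+$. Since $W_k\ge0$, the additional error is at most
$$N\nu\bigl((0,t^+]\setminus(0,t^-]\bigr)\le N\|W_0\|_2(d4^{-h})^{1/2}\le C.\qquad∎$$

The next proof is a two-sided version of Hoffmann-Jørgensen's stopping argument [10]. The values of the stopping time are grouped as in mixing versions of Ottaviani's inequality [3].

**Lemma 5.** *Let $W_0\ge0$. There is a nonincreasing $\theta\ge0$ with $\int_0^\infty\theta\le C$ and the following property. For every $N\ge1$ and $y>0$ there is a random measure*
$$0\le\mu\le\sum_{k=1}^N(W_k\delta_{X_k}+\nu),$$
*which is a function of $Z_1,\dots,Z_N$, such that, with $L$ its total mass and $p=P(S_N^*>y/2)$:*

*(a) $|S_N(t)-S_N(t')|\le4y+\mu((0,t]\triangle(0,t'])$ for all $t,t'$;*

*(b) $S_N^*\le3y+L$;*

*(c) $P(L>x)\le p^2+CN^2x^{-4}+N\theta(x)/x$ for all $x>0$.*

*Proof.* With $k$ ranging over $\{1,\dots,N\}$, define
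$$\sigma=\min\{k:\|S_k\|>y\},\qquad\tau=\max\{k:\|S_N-S_{k-1}\|>y\},$$
where $\min\emptyset=N+1$ and $\max\emptyset=0$. Put
$$I=\{k:\sigma\le k\le\tau\},\qquad\mu=\sum_{k\in I}(W_k\delta_{X_k}+\nu).$$
By definition, $\|S_k\|\le y$ for $k<\sigma$, and $\|S_N-S_k\|\le y$ for $\tau\le k\le N$.

If $I\ne\emptyset$, then $S_N-\sum_{k\in I}Y_k=S_{\sigma-1}+(S_N-S_\tau)$. If $I=\emptyset$, then $\tau\le\sigma-1$ and $S_N=S_{\sigma-1}+(S_N-S_{\sigma-1})$. In both cases
$$\Bigl\|S_N-\sum_{k\in I}Y_k\Bigr\|\le2y.$$
This proves (a) and shows that $\|S_N\|\le2y+L$. For $k\in I$ we have $\|S_k\|\le y+L$, and for $k>\tau$ we have $\|S_k\|\le\|S_N\|+y$. This proves (b).

For (c), note that $P(\sigma\le N)\le p$ and $P(\tau\ge1)\le p$. Let $h\ge1$ be an integer. If $|I|\ge2h$ and $(i-1)h<\sigma\le ih$, then $\tau\ge(i+1)h$. The event $\{(i-1)h<\sigma\le ih\}$ depends only on $(Z_k)_{k\le ih}$. The event $\{\tau\ge(i+1)h\}$ depends only on $(Z_k)_{k\ge(i+1)h}$. Summing over $i\ge1$ with $(i+1)h\le N$ gives
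$$P(|I|\ge2h)\le\sum_i\bigl[p\,P((i-1)h<\sigma\le ih)+\alpha(h)\bigr]\le p^2+\frac Nh\alpha(h). \tag{5}$$

Let $w=2\sqrt A\ge EW_0$. Then
$$L\le2w|I|+2\max_{k\le N}|S_k(1,\dots,1)|.$$
For $x\ge8w$, apply (5) with $h=\lfloor x/(8w)\rfloor$ and apply (3) at $x/4$. This gives (c) with
$$\theta(x)=32w\,\alpha(\lfloor x/(8w)\rfloor)+4\theta_0(x/4).$$
For $x<8w$, the right side of (c) is at least $1$. ∎

The last lemma is the coordinatewise coupling step of [5]. If $g$ is a function of $(Z_1,\dots,Z_N)$, let $g^{(i)}$ be the same function of the $i$-th block $(Z_{(i-1)N+1},\dots,Z_{iN})$. Given $M$, put, for real $g$,
$$T(g)=\max_{m\le M}\Bigl|\sum_{i=1}^m(g^{(i)}-Eg)\Bigr|.$$
The functional $T$ is subadditive, and
$$|g|\le h\quad\Longrightarrow\quad T(g)\le T(h)+2M\,Eh. \tag{6}$$

**Lemma 6.** *If $|g|\le b$ and $z\ge1$, then*
$$P\Bigl(T(g)>C\bigl(\sqrt{zM\,Eg^2}+zb\bigr)\Bigr)\le4e^{-z}+4M\alpha(N).$$

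*Proof.* Apply (T3) recursively along the even indices, and separately along the odd indices. This gives copies $g_i^*$ of $g^{(i)}$, independent within each parity class, with $E|g^{(i)}-g_i^*|\le4b\alpha(N)$. By Markov's inequality, $\sum_{i\le M}|g^{(i)}-g_i^*|\le b$ outside an event of probability at most $4M\alpha(N)$. Now apply the maximal form of Bernstein's inequality to each parity class. ∎

## 4. The oscillation inequality

**Proposition 7.** *There is a nonincreasing $\Theta\ge0$ with $\int_0^\infty\Theta\le C$ and the following property. Let $s\ge0$ be an integer and let $\epsilon\ge2^{-s/4}$. For $n\ge n_0(d,A,s,\epsilon)$, $1\le r\le\log n$ and $q=\epsilon\sqrt{n/r}$,*
$$P\Bigl(\max_{k\le n}\|S_k-S_k\circ\pi_s\|>C(s+1)\epsilon\sqrt{nr}\Bigr)\le C\Bigl(e^{-r}+(\epsilon^{-2}+\epsilon^{-4})\,q\Theta(q)+n^{-1/(16d+16)}\Bigr).$$

*Proof.* By treating $W^+$ and $W^-$ separately, we may assume that $W_0\ge0$. With $\theta$ from Lemma 5, put
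$$\Theta(x)=\theta(x)+\int_x^\infty\theta(u)\,\frac{du}u.$$
Then $\int\Theta=2\int\theta\le C$. Choose
$$M=\lceil n^{1/(4d+4)}\rceil,\quad N=\lceil n/M\rceil,\quad y=\sqrt n\,M^{-1/8},\quad J=\lceil2\log_2M\rceil,\quad b_j=\frac q{(j+1)^3}.$$
For $n\ge n_0$, uniformly in $r$, we have
$$MN\le2n,\qquad M^2\le N,\qquad J>s,\qquad \sqrt N\le 8y\le b_J\le q.$$
Note also that $rq=\epsilon\sqrt{nr}$.

Take $\mu$, $L$ and $p$ from Lemma 5 for these values of $N$ and $y$. Lemma 4, applied to the whole cube, gives $p\le CM^{-3/4}\log^{2d+2}n$. Also $N/q^2\le2M^{-3/4}$. So for $n\ge n_0$ we have $q^2p^2\le N$ and, by Lemma 5(c),
$$P(L>x)\le M^{-4/3}+N\theta(x)/x\qquad(x\ge q). \tag{7}$$
Lemma 5(c) also gives
$$E[L^21_{L\le q}]\le N+\int_{\sqrt N}^q2xP(L>x)\,dx\le N+q^2p^2+CN\le CN. \tag{8}$$
The absence of a logarithm in (8) is the essential point.

**Step 1: truncating the blocks.** Put
$$U=S_N1_{L\le q},\qquad\Delta=M^{-1/3}+2\epsilon^{-2}q\Theta(q).$$
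Lemma 5(b) gives $S_N^*\le q+L$, so $\|U\|\le2q$. By (7),
$$E[(L\wedge rq)1_{L>q}]=\int_0^{rq}P(L>x\vee q)\,dx\le rqM^{-4/3}+N\Theta(q).$$
If a sum of nonnegative terms is at least $rq$, it remains so when each term is capped at $rq$. Since $n/(rq)=\epsilon^{-2}q$, Markov's inequality gives
$$P\Bigl(\sum_{i\le M}L^{(i)}1_{L^{(i)}>q}\ge rq\Bigr)\le\Delta.$$

Outside this event, for all $k\le n$,
$$\Bigl\|S_k-\sum_{i\le\lfloor k/N\rfloor}U^{(i)}\Bigr\|\le2q+2\sum_{i\le M}L^{(i)}1_{L^{(i)}>q}\le4rq. \tag{9}$$
Indeed, a block with $L^{(i)}>q$, complete or not, contributes at most $2L^{(i)}$. A final incomplete block with $L^{(i)}\le q$ contributes at most $2q$.

Next, (7) gives $MP(L>q)\le r\Delta$. Since $EU(t)=-E[S_N(t)1_{L>q}]$, the Cauchy–Schwarz inequality yields
$$M\|EU\|\le M\sqrt{8AN\,P(L>q)}\le C\sqrt{nr\Delta}. \tag{10}$$

**Step 2: refining the grids.** Define a deterministic measure by
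$$\eta(B)=N^{-1}E[L\,\mu(B)1_{L\le q}].$$
By (8), its total mass is at most $C$. Since $\eta\le2q\nu$, its marginals have no atoms. Add to $D_j$ the quantiles of orders $i2^{-j}$, $1\le i\le2^j$, of each normalized marginal of $\eta$. (If $\eta=0$, add nothing.) This gives nested grids $D_j'\supset D_j$ with $|D_j'|\le C2^j$.

Write $t_j=\pi_{D_j'}t$ and $H_j(t)=H_{D'_j}(t)$. Then
$$E[\mu(H_j(t))^21_{L\le q}]\le N\eta(H_j(t))\le CN2^{-j}. \tag{11}$$

Let $\omega_j(t)$ be the supremum of $|U(t')-U(t'')|$ over $t',t''$ in the $D'_j$-cell of $t$. It is measurable by right continuity, nonincreasing in $j$, and at most $4q$. By (4) and Lemma 5(a),
$$\omega_j(t)\le\bigl(4y+\mu(H_j(t))\bigr)1_{L\le q}.$$
For $j\le J$ we have $b_j\ge8y$. So $\omega_j(t)>b_j$ implies $\omega_j(t)\le2\mu(H_j(t))1_{L\le q}$, and (11) gives
$$E[\omega_j(t)^21_{\omega_j(t)>b_j}]\le CN2^{-j}. \tag{12}$$

At the last level we use Lemmas 3 and 4 with $H=H_J(t)$. By (4), the increments of $S_N(\cdot)$ and of $S_N(H\cap(0,\cdot\,])$ agree within the cell. Thus
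$$E\,\omega_J(t)^2\le C\bigl(N2^{-J}\log^{2d+2}n+1\bigr)\le CN2^{-3J/4}. \tag{13}$$

**Step 3: chaining.** We use adaptive truncation, as in Ossiander [13]. Let $\kappa=\kappa(t)$ be the first $j\in\{s,\dots,J-1\}$ with $\omega_j(t)>b_j$, and let $\kappa=J$ if there is none. Define
$$f_{s,t}=U(t_s)-U(\pi_st),\qquad f_{j,t}=\bigl(U(t_j)-U(t_{j-1})\bigr)1_{\kappa\ge j}\quad(s<j\le J),$$
$$h_{j,t}=\omega_j(t)1_{\kappa=j}\quad(s\le j\le J).$$
By telescoping,
$$\Bigl|U(t)-U(\pi_st)-\sum_{j=s}^Jf_{j,t}\Bigr|=|U(t)-U(t_\kappa)|\le\sum_{j=s}^Jh_{j,t}.$$
So (6) gives
$$T\bigl(U(t)-U(\pi_st)\bigr)\le\sum_{j=s}^J\bigl(T(f_{j,t})+T(h_{j,t})+2M\,Eh_{j,t}\bigr). \tag{14}$$

The variables $f_{j,t}$ and $h_{j,t}$ have three properties.

* They depend on $t$ only through $t_j$, because the grids are nested. So there are at most $C2^{dj}$ of them at level $j$.
* They are bounded by $4q$ if $j=s$, and by $b_{j-1}$ if $j>s$. The latter holds because $\kappa\ge j$ implies $\omega_{j-1}(t)\le b_{j-1}$.
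* Their second moments are at most $CN2^{-3j/4}$. For $f_{j,t}$ this follows from Lemma 3 and (4). For $h_{j,t}$ it follows from (12) and (13).

Apply Lemma 6 separately to each variable at level $j$, with $z=r+dj\le dr(j+1)$. The total exceptional probability is at most
$$C\sum_{j=s}^J2^{dj}\bigl(e^{-r-dj}+M\alpha(N)\bigr)\le Ce^{-r}+CM^{2d+2}/n\le Ce^{-r}+Cn^{-1/2}.$$
Outside the exceptional event, for every $t$, the $T$-terms on the right of (14) sum to at most
$$C\sqrt{nr}\sum_{j\ge s}2^{-3j/8}\sqrt{j+1}+Crq\Bigl(s+1+\sum_{j>s}\frac{j+1}{j^3}\Bigr)\le C(s+1)\epsilon\sqrt{nr}.$$

For $j<J$, (12) gives $Eh_{j,t}\le CN2^{-j}/b_j$. Together with (13), this yields
$$\sum_{j=s}^JM\,Eh_{j,t}\le C\,\frac nq\sum_{j\ge s}(j+1)^32^{-j}+C\sqrt n\,M^{-1/4}\le C\epsilon\sqrt{nr}.$$
Here we used $n/q=\sqrt{nr}/\epsilon$, the bound $\sum_{j\ge s}(j+1)^32^{-j}\le C2^{-s/2}\le C\epsilon^2$, and $n\ge n_0$.

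**Conclusion.** Outside the exceptional events of Steps 1 and 3, inequalities (9), (10) and (14) give
$$\max_{k\le n}\|S_k-S_k\circ\pi_s\|\le C\sqrt{nr}\,\bigl((s+1)\epsilon+\sqrt\Delta\bigr).$$
If $\Delta\le\epsilon^2$, this is the required threshold. If $\Delta>\epsilon^2$, then $\epsilon^{-2}\Delta>1$. In both cases the probability in the proposition is at most
$$Ce^{-r}+Cn^{-1/2}+(1+\epsilon^{-2})\Delta.$$
Finally, $(1+\epsilon^{-2})M^{-1/3}\le n^{-1/(16d+16)}$ for $n\ge n_0$. ∎

## 5. Proof of Theorem 1

Since $\Theta$ is nonincreasing and integrable, we have $x\Theta(x)\le C$, and $x\Theta(x)\to0$ as $x\to\infty$. For the same reason, $\sum_iq_i\Theta(q_i)<\infty$ whenever $q_i>0$ and $\liminf q_{i+1}/q_i>1$.

**The Gaussian limit.** By (T1), the series defining $\Gamma$ converges uniformly. So $\Gamma$ is continuous on $[0,1]^{2d}$, and $\Gamma(t,t')=\lim n^{-1}E[S_n(t)S_n(t')]$. By Lemma 3, a centered Gaussian process $G$ with this covariance satisfies
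$$\sup_tE\bigl(G(t)-G(\pi_jt)\bigr)^2\le C2^{-j}. \tag{15}$$
Since $|D_j^d|\le C2^{dj}$, its covering numbers are polynomial. Dudley's entropy theorem and the continuity of $\Gamma$ give a version of $G$ in $C([0,1]^d)$. Let $K(u,\cdot)$ be the Brownian motion in this space with $K(1,\cdot)$ distributed as $G$.

**(i)** Fix $s$ and consider the vector process $(n^{-1/2}S_{\lfloor nu\rfloor}(t))_{t\in D_s^d}$. By (T4), each linear combination of its coordinates converges to a Brownian motion. So the vector process is tight, and every limit is continuous and has Gaussian increments with the required covariance. These increments are independent because $\alpha(k)\to0$. Hence $n^{-1/2}S_{\lfloor nu\rfloor}(\pi_st)$ converges weakly to $K(u,\pi_st)$.

As $s\to\infty$, $K(u,\pi_st)\to K(u,t)$ uniformly almost surely. Proposition 7, with $\epsilon=2^{-s/4}$ and $r=s+1$, gives
$$\limsup_nP\Bigl(\max_{k\le n}\|S_k-S_k\circ\pi_s\|>C(s+1)^{3/2}2^{-s/4}\sqrt n\Bigr)\le Ce^{-s}.$$
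Testing against bounded Lipschitz functions and letting $s\to\infty$ proves (i).

**(ii)** Apply Proposition 7 with $\epsilon=2^{-s/4}$, $n=2^i$ and $r=2\log i$. The corresponding values $q_i$ satisfy $q_{i+1}/q_i\to\sqrt2$, so the probabilities are summable in $i$. By the Borel–Cantelli lemma,
$$\limsup_n\frac{\|S_n-S_n\circ\pi_s\|}{\ell_n}\le C(s+1)2^{-s/4}\quad\text{a.s.} \tag{16}$$

Enumerate the dense set $\bigcup_jD_j^d$ as $t^1,t^2,\dots$. The $\ell^2$-valued variables $(2^{-i}Y_k(t^i))_{i\ge1}$ have norm at most $|W_k|+E|W_0|$, so (T4) applies to them. The approximating Gaussian vectors have the law of $(2^{-i}G(t^i))_{i\ge1}$. After the weights are removed, they extend by continuity to independent copies $G_k$ of $G$. With $K_n=\sum_{k\le n}G_k$, we obtain, simultaneously for all $s$,
$$\|(S_n-K_n)\circ\pi_s\|=o(\ell_n)\quad\text{a.s.} \tag{17}$$

The LIL for i.i.d. Gaussian vectors [12, Chapter 8] and (15) give
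$$\limsup_n\frac{\|K_n-K_n\circ\pi_s\|}{\ell_n}\le C2^{-s/2}\quad\text{a.s.} \tag{18}$$
Combining (16), (17) and (18) and letting $s\to\infty$ shows that $\|S_n-K_n\|=o(\ell_n)$ almost surely. The remaining assertions follow from the compact LIL for $K_n$.

**(iii)** We may assume that $W_0\ge0$. In Proposition 7 take $s=0$, and take $r$ and $\epsilon$ to be large constants depending only on $d$ and $A$. Apply (3) at the points of $D_0^d$, of which there are at most $C$, using $x\theta_0(x)\le C$. This yields $n_1$ and $C_1\ge1$, depending only on $d$ and $A$, such that
$$P(S_n^*>C_1\sqrt n)\le1/98\qquad(n\ge n_1).$$

Lemma 5, with $N=n$ and $y=2x$, gives
$$P(S_n^*>7x)\le P(S_n^*>x)^2+Cn^2x^{-4}+n\theta(x)/x.$$
Multiply by $2x$ and integrate over $x\ge C_1\sqrt n$. For $n\ge n_1$ we get
$$\tfrac1{49}E(S_n^*)^2\le C_1^2n+\tfrac1{98}E(S_n^*)^2+Cn.$$
The trivial bound $E(S_n^*)^2\le16An^2$ allows us to subtract, and it also covers $n<n_1$. Hence $E(S_n^*)^2\le Cn$ for all $n$.

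Now let $W_k\equiv1$. Put $A_0=\sum_{k\ge0}\alpha(k)$ and $b=\lceil A_0\rceil\le4A_0$. Since $\sum_{k\ge1}\alpha(bk)\le A_0/b\le1$, each of the $b$ subsequences $(X_{a+bk})_k$ satisfies (2) with $A=5/2$. For $n\ge b$, Minkowski's inequality gives
$$\bigl(E(S_n^*)^2\bigr)^{1/2}\le C(d)\,b\sqrt{\lceil n/b\rceil}\le C(d)\sqrt{2bn}.$$
For $n<b$ we have $S_n^*\le n\le\sqrt{bn}$. This completes the proof. ∎

## 6. Proof of Theorem 2

Replace $c_k$ by $\min(c_k,1/(2k))$. The series still diverges, by Cauchy condensation. Let $\Lambda$ satisfy $P(\Lambda=k)=(c_k-c_{k+1})/k$ for $k\ge2$, with the remaining mass at $1$. Then
$$P(\Lambda=1)>0,\qquad E(\Lambda-k)^+\le c_k\quad(k\ge1),\qquad E\Lambda^2=\infty.$$

Take independent copies $(\Lambda_i)_{i\in\mathbb Z}$ of $\Lambda$ and, independently, i.i.d. uniform variables $(V_i)_{i\in\mathbb Z}$. Set
$$i(k)=\min\{i\le k:i+\Lambda_i>k\},\qquad X_k=V_{i(k)}.$$
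The minimum exists almost surely because $E\Lambda<\infty$, and $i(k)$ is nondecreasing in $k$. The sequence $(X_k)$ is stationary with uniform marginals.

The past $(X_m)_{m\le0}$ is a function of $(\Lambda_i,V_i)_{i\le0}$. The future $(X_m)_{m\ge k}$ agrees with a function of $(\Lambda_i,V_i)_{i\ge1}$ unless $i+\Lambda_i>k$ for some $i\le0$. That event has probability at most $E(\Lambda-k)^+$. Hence $\alpha(k)\le c_k$.

The variables $N_i=\#\{k:i(k)=i\}\le\Lambda_i$ form a stationary ergodic sequence. We have $N_0=\Lambda_0$ on the event $\{\Lambda_{-j}\le j\text{ for all }j\ge1\}$, which is independent of $\Lambda_0$ and has positive probability. So $EN_0^2=\infty$.

Put $\varepsilon_i=2\cdot1_{V_i\le1/2}-1$ and $N_{i,n}=\#\{1\le k\le n:i(k)=i\}$. Then
$$2S_n(1/2)=\sum_i\varepsilon_iN_{i,n}.$$
Since $\Lambda_i/i\to0$ almost surely, for large $n$ we have $N_{i,n}=N_i$ whenever $1\le i\le n/2$. The ergodic theorem gives $n^{-1}\sum_iN_{i,n}^2\to\infty$ almost surely. Conditionally on $(\Lambda_i)$, the Paley–Zygmund inequality shows that $4S_n(1/2)^2\ge\frac12\sum_iN_{i,n}^2$ with probability at least $1/12$. So $n^{-1/2}S_n(1/2)$ is not tight.

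Finally, let $n_j=\#\{k\ge1:i(k)\le j\}$. Almost surely $n_j\to\infty$, $n_j=O(j)$, and
$$2S_{n_j}(1/2)=2S_{n_0}(1/2)+\sum_{i=1}^j\varepsilon_iN_i.$$
Conditionally on $(\Lambda_i)$, the quantity $\limsup_j|\sum_{i=1}^j\varepsilon_iN_i|/\ell_j$ is almost surely a constant $c\in[0,\infty]$. Reversing the signs for which $N_i>b$ leaves this constant unchanged. Averaging the original and the reversed sums, and applying Kolmogorov's LIL, gives
$$c\ge\limsup_j\ell_j^{-1}\Bigl|\sum_{i=1}^j\varepsilon_iN_i1_{N_i\le b}\Bigr|=\bigl(E[N_0^21_{N_0\le b}]\bigr)^{1/2}.$$
Letting $b\to\infty$ shows that $c=\infty$. ∎
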